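\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\cA{{\mathcal A}}\def\cK{{\mathcal K}}\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}\def\cS{{\mathcal S}}\def\cV{{\mathcal V}}

\begin{document}

\title[Implosion for the Navier-Stokes-Korteweg system]{Finite time implosion for the compressible Navier-Stokes system with constant capillarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Navier-Stokes-Korteweg system with constant viscosity and capillarity coefficients and a polytropic pressure law. Its small solutions are known to be global and analytic. We prove that large solutions may blow up. If the adiabatic exponent is large enough then, whatever the coefficients, there exist smooth data with positive density and arbitrarily small energy for which the density and the velocity become infinite in finite time. The result also holds without viscosity.

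The singularity is described by a smooth, exactly self-similar solution of the Euler-Korteweg system, in which capillarity acts at leading order. The construction of that solution is the main part of the paper.
\end{abstract}

\maketitle

\section{Introduction}

In diffuse interface models of capillary fluids, the liquid and its vapor share one density field, and the energy penalizes the gradient of that field. The equations go back to Korteweg, and were derived in modern form by Dunn and Serrin \cite{DS}. We consider their most common version, in which the viscosities $\mu,\lambda$ and the capillarity $\kappa>0$ are constants:
\begin{equation}\label{NSK}
\left\{\begin{array}{l}
\partial_t\varrho+\div(\varrho u)=0,\\[1ex]
\partial_t(\varrho u)+\div(\varrho u\otimes u)-\mu\Delta u-(\lambda+\mu)\nabla\div u+\nabla P(\varrho)=\kappa\varrho\nabla\Delta\varrho .
\end{array}\right.
\end{equation}
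Here $x\in\R^3$, $P(\varrho)=\varrho^\gamma/\gamma$, and $(\varrho,u)$ tends to $(\bar\varrho,0)$ at infinity for some $\bar\varrho>0$. The usual assumption on the viscosities is
\begin{equation}\label{visc}
\mu>0\quad\hbox{and}\quad\nu\triangleq\lambda+2\mu>0 .
\end{equation}
Smooth solutions do not increase the energy
$$\int_{\R^3}\Bigl(\frac12\varrho|u|^2+\frac\kappa2|\nabla\varrho|^2+\frac{P(\varrho)-P(\bar\varrho)-P'(\bar\varrho)(\varrho-\bar\varrho)}{\gamma-1}\Bigr)dx .$$

Because of the capillary term, the density is smoothed as well as the velocity. For small data, this leads to the following statement, due to Danchin and Desjardins \cite{DD} for existence and to Charve, Danchin and Xu \cite{CDX} for analyticity.

\begin{thm}\label{thm:small}
Assume \eqref{visc}. If $\varrho_0-\bar\varrho$ is small in $\dot B^{1/2}_{2,1}\cap\dot B^{3/2}_{2,1}$ and $u_0$ is small in $\dot B^{1/2}_{2,1}$, then \eqref{NSK} has a unique global solution in the corresponding critical space, and it is analytic in $x$ for $t>0$.
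\end{thm}

It is natural to ask whether this smoothing prevents singularities for large data. For some density-dependent coefficients it does. When $\mu=\varrho$, $\lambda=0$ and the capillarity is $1/\varrho$, large solutions are global in dimension three if $\gamma<8/3$, see \cite{HMZ,HGL}, and \cite{GHMZ} for neighboring power laws. In the other direction, Gu and Huang \cite{GH} constructed imploding solutions for $\mu\propto\varrho^\alpha$ and a capillarity proportional to $\varrho^{2\alpha-3}$, with $\alpha<1/2$, a negative bulk viscosity and $\gamma<1+2/\sqrt3$. Their work is the closest to ours. Like the results of \cite{MRRS,BCG,SWWZ,CLZ} on the Navier-Stokes equations, it perturbs a smooth self-similar implosion of the Euler equations.

That approach does not apply when $\kappa$ is constant. Along an Euler implosion with length scale $(T^*-t)^{1/r}$, the ratio of the capillary force to the pressure force stays bounded only if $\gamma>2$ and $r\geq2+1/(\gamma-2)$, and the three-dimensional profiles used in those works have $r<2$. We shall instead work at the scaling for which the two forces balance. Set
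\begin{equation}\label{ab}
a\triangleq\frac1{\gamma-\frac32}\quad\hbox{and}\quad b\triangleq\frac12-\frac a4\cdotp
\end{equation}
Our main result shows that the smallness assumption of Theorem \ref{thm:small} cannot be removed.

\begin{thm}\label{thm:main}
There exists $\gamma_0$ with the following property. Let $\gamma\geq\gamma_0$, $\kappa>0$, $\bar\varrho>0$ and $e_0>0$, and assume either \eqref{visc} or $\mu=\lambda=0$. Then there are spherically symmetric data with
$$(\varrho_0-\bar\varrho,u_0)\in C_c^\infty(\R^3),\qquad\inf\varrho_0>0,$$
and with energy at most $e_0$, for which the smooth solution of \eqref{NSK} has a finite lifespan $T^*$. Its density is bounded away from zero on $[0,T^*)\times\R^3$ and, for $x$ in a fixed neighborhood of the origin,
$$\varrho(t,x)\approx\bigl((T^*-t)^b+|x|\bigr)^{-a/b},\qquad\|u(t)\|_{L^\infty}\approx(T^*-t)^{b-1}.$$
\end{thm}

Rescaling $\varrho$, $t$ and $x$, we assume from now on that $\kappa=\bar\varrho=1$. The singularity is described by the solution given in the next statement.

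\begin{thm}\label{thm:profile}
There exists $C_0$ such that, for every large enough $\gamma$, there are smooth radial functions $R>0$ and $\Phi$ on $\R^3$ for which, with $\tau=T^*-t$,
\begin{equation}\label{ansatz}
\varrho=\tau^{-a}R(x/\tau^b),\qquad u=\tau^{b-1}(\nabla\Phi)(x/\tau^b)
\end{equation}
solves \eqref{NSK} with $\mu=\lambda=0$. They satisfy $|\nabla^j(\Phi,\sqrt R)|\leq C_{j,\gamma}\jy^{-j-\frac a{2b}}$ for all $j\geq0$, and
\begin{equation}\label{unif}
\Bigl|\log R+\frac ab\log\jy\Bigr|+\jy^2|\nabla^2(\Phi,\sqrt R)|\leq C_0\,a .
\end{equation}
\end{thm}

\begin{rem}
For the solutions of Theorem \ref{thm:main}, we shall see that $\tau^a\varrho(t,\tau^by)\to R(y)$ and $\tau^{1-b}u(t,\tau^by)\to\nabla\Phi(y)$ locally uniformly. The proof gives no usable value of $\gamma_0$. It says nothing about moderate $\gamma$ or about dimension two.
\end{rem}

Let us describe the proof of Theorem \ref{thm:profile}. The profile equations have a limit as $\gamma\to\infty$, with a first integral $\omega$ that we take large. Solutions that are regular at the origin carry a fast oscillation, which has to be absent at infinity. Going inward from a non-oscillating solution, an oscillation is created near the sonic point, by an effect that lies beyond all orders of perturbation theory, as in \cite{KS}. We do not compute it. We show with two monotone quantities, of a type classical for third order equations \cite{La}, that its amplitude takes all the values we need. We then show by polynomial approximation, in the spirit of \cite{Yo}, that its phase varies much more slowly than the phase accumulated between the sonic point and the origin. A topological argument concludes.

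To pass to Theorem \ref{thm:main}, we use the complex formulation and the gauge of Benzoni-Gavage, Danchin and Descombes \cite{BDD}. The unstable modes are removed by a finite-dimensional topological argument, as in \cite{MRRS,BCG}.

Section \ref{sec:profile} contains the proof of Theorem \ref{thm:profile}, and Section \ref{sec:blowup} that of Theorem \ref{thm:main}. Some classical tools and two elementary lemmas are gathered in the appendix. We write $\jy=(1+|y|^2)^{1/2}$ and $s_+=\max(s,0)$. The notation $f\lesssim g$ stands for $f\leq Cg$, and $f\approx g$ for $f\lesssim g\lesssim f$.

\section{The self-similar profile}\label{sec:profile}

\subsection{Reduction to an ordinary differential system}

Let $r=|y|$ and $\nabla\Phi=U(r)y/r$. The ansatz \eqref{ansatz} leads to
$$aR+(br+U)R'+R\Bigl(U'+\frac{2U}r\Bigr)=0,\qquad(1-b)U+(br+U)U'+R^{\gamma-2}R'=(\Delta R)'.$$
We set $R=e^{a\ell}$ and $U=-abr\chi$, and denote $r\,d/dr$ by a dot. Eliminating $U'$ from the second equation, we get
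\begin{equation}\label{ODE}
\left\{\begin{array}{l}
\dot\ell=K,\qquad\dot\chi=b^{-1}-3\chi+(1-a\chi)K,\\[1ex]
\eps^2\bigl(\ddot K-(1-3aK)\dot K-(2-aK)(K+aK^2)\bigr)+VK=Q,
\end{array}\right.
\end{equation}
where
$$h=\frac{e^{(1+\frac a2)\ell}}{(br)^2},\quad\eps=\frac{e^{\frac a2\ell}}{br^2},\quad V=(1-a\chi)^2-h,\quad Q=\Bigl(3-\frac1b\Bigr)\chi-2a\chi^2-\frac{1-a\chi}b\cdotp$$
Note that
\begin{equation}\label{heps}
\dot h=\bigl((1+\tfrac a2)K-2\bigr)h,\qquad\dot\eps=(\tfrac a2K-2)\eps .
\end{equation}
We call $(\ell,\chi,K,\dot K)$ the \emph{state}. The origin is a regular singular point of \eqref{OD\-E}. Given $\ell(0)$ and $\ell''(0)$, there is a unique local solution that is analytic in $r^2$, and it depends smoothly on these two numbers and on $a$. Such solutions are called \emph{regular}.

System \eqref{ODE} makes sense for $a=0$, $b=1/2$. In that case we put $\xi=r^2/4$, so that $\eps=1/(2\xi)$, $h=e^\ell/\xi$, $V=1-h$ and $Q=\chi-2$. The quantity
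$$\Omega\triangleq\chi-h+\eps^2(\dot K+K)$$
satisfies $\dot\Omega=-2\Omega$. Hence $\omega\triangleq\xi\Omega$ is a first integral. For given $\omega$, the system takes the two forms
\begin{equation}\label{form1}
\eps^2(\ddot K-K)+V(K+1)=\Omega-1,\qquad\dot V=(2-K)(1-V),
\end{equation}
and, with $z\triangleq K/(2\xi)-i\chi$,
\begin{equation}\label{form2}
\partial_\xi\bigl(\xi^{3/2}e^{i\xi}z\bigr)=\sqrt\xi\,e^{i\xi}(e^\ell+\omega-i),\qquad\partial_\xi\ell=\Re z .
\end{equation}

We shall choose a small $\theta>0$, then a large integer $N$, then a large $\omega_0$, and finally a small $a$. For $\omega\in[\omega_0,2\omega_0]$ we set
$$L=\log\omega_0,\qquad T=\omega_0^\theta,\qquad\delta=(2\omega)^{-2/3},\qquad s=\tfrac12\log(\xi/\omega).$$
The dot is then $d/ds$. In this section, the constants $c,C,C_j$, and thus all exponents, do not depend on $\theta,N,\omega_0$. The constants in $O(\cdot)$ may depend on $\theta$ and $N$. A quantity is \emph{negligible} if it is $O(\omega_0^{C-N\theta})$.

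\subsection{The linearized system and slow curves}

\begin{lem}\label{lem:lin}
Consider a curve that satisfies the first line of \eqref{ODE} and
\begin{equation}\label{H}
\eps\leq1,\qquad h+h|K|+a(|K|+|\dot K|+|\chi|)\leq C,\qquad V\geq-C\eps^{2/3}.
\end{equation}
Divide the last equation of \eqref{ODE} by $\eps^2$, linearize about the curve, and let $(\ell_1,\chi_1,K_1)$ solve the resulting system. With $V_*=\max(V,\eps^{2/3})$ and $J=\eps^2\dot K_1$, the quantity
$$\cN=J^2+\eps^2V_*K_1^2+(V_*\ell_1+J)^2+\bigl((1-a\chi)\ell_1-\chi_1\bigr)^2$$
satisfies $|\dot\cN|\leq C\cN/V_*$.
\end{lem}

\begin{proof}
By \eqref{H}, we have $|\dot V_*|+a|\dot\chi|+|\dot\eps/\eps|\leq C$, $\dot\ell_1=K_1$ and
$$|\dot\chi_1-(1-a\chi)K_1|\leq C|\chi_1|,\qquad|\dot J+VK_1|\leq C\bigl(|\ell_1|+|\chi_1|+|J|+\eps^2|K_1|\bigr).$$
Both right-hand sides are at most $C\sqrt\cN/V_*$, and so is $(V_*-V)|K_1|$. When $\cN$ is differentiated, the terms $V_*K_1J$ cancel between the first two squares. The terms in $K_1$ cancel inside each of the last two squares. What remains is bounded by $C\cN/V_*$.
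\end{proof}

Next we build approximate solutions that do not oscillate. Where $V>0$, let $K_0=Q/V$ and $\eta=\eps^2/V^3$. Let $\mathcal P$ be the ring of polynomials in $(K_0,h,\chi,\eta)$ with coefficients smooth in $a$. For $K\in\mathcal P$, differentiation along the vector field of $(h,\chi,\eps)$ given by \eqref{ODE} and \eqref{heps}, followed by multiplication by $V$, maps $\mathcal P$ to itself. The last equation of \eqref{ODE} thus reads $K=\mathcal T(K)$, where $\mathcal T(K)\in K_0+\eta\mathcal P$. Moreover, $K-\tilde K\in\eta^n\mathcal P$ implies $\mathcal T(K)-\mathcal T(\tilde K)\in\eta^{n+1}\mathcal P$. So $\cK_n\triangleq\mathcal T^n(K_0)$ solves that equation up to an error in $\eta^{n+1}\mathcal P$.

A \emph{slow curve} is a solution of the first line of \eqref{ODE} with $K=\cK_N(h,\chi,\eps)$. Its states are called \emph{slow states}.

Let $a=0$. By the implicit function theorem, as long as $\eta$ is small and $(\Omega-1)/V$ is bounded, the slow states with given $\omega$ and $s$ are parametrized by $V$. On them, $K$ and $V\dot K$ are smooth functions of $((\Omega-1)/V,V,\eta)$, and
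\begin{equation}\label{slowK}
K=-1+\frac{\Omega-1}V+O(\eta),\qquad\dot K=O(1/V).
\end{equation}
We shall also use this for $\Omega\leq2L^2$ and $V\geq c$. The constants are then polynomial in $L$, which is harmless as $\eta\leq\omega_0^{-1}$ there. Along the slow curves used below, $\Omega=e^{-2s}$ up to a negligible error.

\begin{lem}\label{lem:shadow}
Consider a slow curve on an interval $I\subset[-L,\infty)$ of values of $s$. Assume \eqref{H}, $|K_0|+|\chi|\leq CL^2$, and
$$V\geq c\max\bigl(\delta T,\min(|s|,1)\bigr),\qquad c\,\omega_0^{-1}e^{-3s_+}\leq\eps\leq CL^2\omega_0^{-1}e^{-s_+}.$$
Then there is a solution of \eqref{ODE} on $I$ whose state is within $T^{-N}e^{-Ns_+}$ of that of the curve. If $I$ is bounded, the two states agree at its right end. The solution depends continuously on the curve and on $a$.
\end{lem}

\begin{proof}
We have $\int_s^{s'}d\sigma/V\leq CL+C|s-s'|$. Passing from $\sqrt\cN$ to the Euclidean norm of the state costs a fixed power of $\eps$. By Lemma \ref{lem:lin}, the linearized propagator between $s$ and $s'$ is thus bounded by $\omega_0^Ce^{C(s_++s'_+)}$. The second derivatives of the vector field near the curve obey a similar bound.

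Since $\eta\leq CL^4T^{-3}e^{-2s_+}$, the curve solves \eqref{ODE}, written as a first order system, up to an error $\omega_0^CT^{-2N}e^{(C-2N)s_+}$. Write Duhamel's formula for the difference, integrating from the right end of $I$. If $N\theta$ is large, it defines a uniform contraction of the set of differences bounded by $T^{-N}e^{-Ns_+}$.
\end{proof}

\subsection{The exterior solutions}

Let $m_\pm=(3\pm\sqrt{17})/2$ be the roots of $m^2-3m-2$, so that $m_+\simeq3.56$ and $m_-\simeq-0.56$. For $p\in[T^{-2/5},T]$ and $\omega\in[\omega_0,2\omega_0]$, consider the slow state of the system with $a=0$ such that
\begin{equation}\label{start}
s=\delta T,\qquad V=\delta(m_+T+p).
\end{equation}
Along the slow curve issued from it, \eqref{slowK} gives $\dot V\geq2(1-V)$. Hence $V\geq1-e^{-2s}$, $K$ is bounded, and $(h,\chi,\eps)\to0$ as $s\to\infty$.

For all small $a\geq0$, we have near $(h,\chi,\eps)=0$ on slow curves $K=-1/b+O(|\chi|+h+\eps^2)$ and
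$$\dot\chi=-\frac\chi b+O(\chi^2+h+\eps^2),\qquad\frac{\dot h}{2h},\ \frac{\dot\eps}\eps=-\frac1b+O(|\chi|+h+\eps^2).$$
This point is therefore a sink, uniformly in $a$. So, if $a$ is small in terms of $\omega_0$, the slow curve with the same initial values of $(r,\ell,\chi)$ as above also tends to it, and satisfies the assumptions of Lemma \ref{lem:shadow} on $[\delta T,\infty)$. We call the solution given by that lemma the \emph{exterior solution} with parameters $(p,\omega,a)$.

\begin{lem}\label{lem:decay}
As $r\to\infty$, the exterior solution satisfies $\eps\approx r^{-1/b}$, and
$$|K+b^{-1}|+|\dot K|+|\chi|+|\dot\chi|\lesssim\eps$$
uniformly in $(p,\omega,a)$. All higher dot derivatives of $K$ and $\chi$ are $O(\eps)$.
\end{lem}

\begin{proof}
The first claims hold on the slow curve by the equations at the sink, hence for the exterior solution by Lemma \ref{lem:shadow}.

For $n\geq N$, let $w=K-\cK_n(h,\chi,\eps)$ along the exterior solution. The derivatives of $(h,\chi,\eps)$ are affine in $K$. Subtracting the approximate equation for $\cK_n$ from the equation for $K$ thus gives
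$$\eps^2(\ddot w+\beta_1\dot w+\beta_2w)+Vw=O(\eps^{2n+2}).$$
As $\cK_n-K_0=O(\eps^2)$, we have $|\beta_i|\leq C$ for large $s$, with $C$ independent of $n$. So $e\triangleq(\eps^2\dot w^2+Vw^2)^{1/2}$ satisfies $|\dot e|\leq Ce+O(\eps^{2n+1})$. We know that $e=O(e^{-Ns})$ with $N>C$. Integrating from infinity yields $e=O(\eps^{2n})$.

By the equation, each further derivative of $w$ costs at most a fixed power of $\eps$. Since $n$ is arbitrary, $\cK_n$ is smooth and the vector field vanishes at the sink, the last claim follows.
\end{proof}

\subsection{Crossing the sonic point}

Until Subsection \ref{ss:end} we take $a=0$. Set $x=s/\delta$ and $v=V/\delta$. In this subsection, primes denote $d/dx$. We have $K=2-v'/(1-\delta v)$, and \eqref{form1} becomes
\begin{equation}\label{inner}
v'''+vv'-3v-2x=\delta\,F(x,v,v',v'',\delta).
\end{equation}
Where $|x|+|v|+|v'|+|v''|\leq CT$, the derivatives of order $j$ of $F$ are bounded by $T^{C_j}$. Note that $\delta T^C\leq T^{-100}$ if $\theta$ is small. Define
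$$w_\pm=v-m_\pm x,\qquad G_\pm=\tfrac12(w_\pm'')^2+\tfrac12v(w_\pm')^2-m_\mp w_\pm w_\pm' .$$
Then $w_\pm'''+vw_\pm'-m_\mp w_\pm=\delta F$, whence
\begin{equation}\label{Gprime}
G_\pm'=\bigl(\tfrac12v'-m_\mp\bigr)(w_\pm')^2+\delta Fv''.
\end{equation}
By \eqref{slowK}, slow states with $|x|=T$ and $T/3\leq v\leq CT$ satisfy
\begin{equation}\label{slowin}
w_\pm'=\frac{m_\mp w_\pm}v+O(T^{-3}),\qquad v''=O(T^{-1}),\qquad G_\pm=-\frac{m_\mp^2w_\pm^2}{2v}+O(T^{-2}).
\end{equation}

We now measure the oscillation of a state at $x=-T$ such that
\begin{equation}\label{range}
T/2\leq v\leq CT,\qquad|v'|\leq5,\qquad|v''|\leq C\sqrt T .
\end{equation}
Up to a function of $(x,\omega)$, the quantity $\ell-\chi$ equals
$$\log(1-V)+V+\eps^2(\dot K+K)=-\delta^2\bigl(\tfrac12v^2+v''+O(\delta T^C)\bigr).$$
Along the slow states, the last bracket has derivative $v+o(1)$ with respect to $v$. So there is a unique nearby slow state with the same $x$, $\omega$ and $\ell-\chi$. We call it the \emph{companion} state and denote its components with a bar. Let
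\begin{equation}\label{Zdef}
Z\triangleq\eps(K-\bar K)-i\sqrt{\bar V}\,(\ell-\bar\ell).
\end{equation}
Then $\delta^{-3/2}Z$ is a smooth function of $(v,v',v'',\delta)$, close to $\bar v'-v'+i\sqrt{\bar v}\,(v-\bar v)$, with derivatives of order $j$ bounded by $T^{C_j}$. In the variables $(v,v',v'')$, the distance between the state and its companion is at most $CT\delta^{-3/2}|Z|$.

\begin{prop}\label{prop:sonic}
There is $p_*<T$ such that, for $p\in[p_*,T]$ and $\omega\in[\omega_0,2\omega_0]$, the exterior solution extends to $x=-T$ and satisfies \eqref{range} there. Up to a negligible error, $\delta^{-3/2}Z$ equals a function $\mathfrak m(p,\omega)$ with the following properties:
\begin{enumerate}
\item its derivatives of order $j$ in $(p,\omega/\omega_0)$ are $O(T^{C_j})$;
\item $\mathfrak m(T,\omega)$ is negligible;
\item $|\mathfrak m(p_*,\omega)|\geq T^{-10}/2$.
\end{enumerate}
\end{prop}

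\begin{proof}
We study the solution of \eqref{inner} that starts exactly from the slow state \eqref{start}, and we let $\mathfrak m$ be its value of $\delta^{-3/2}Z$. First take $\omega=\omega_0$. Say that $p$ is \emph{tame} if this solution exists on $[-T,T]$ and satisfies there
\begin{equation}\label{tame}
v'\geq-1\quad\hbox{and}\quad w_-\geq-1 .
\end{equation}

\emph{Step 1: a priori bounds.} Assume \eqref{tame} on $[x_1,T]$. By \eqref{slowin}, at $x=T$ we have $w_+'<0$ and $G_+\leq-cT^{-9/5}$. As long as $G_+<0$, the function $w_+'$ cannot vanish, so that $w_+'<0$ and $w_+\geq p$. Together with \eqref{tame}, this gives
\begin{equation}\label{apriori}
-1\leq v'\leq m_+,\qquad|x|/2-1\leq v\leq CT,\qquad|v''|\leq C\sqrt T,
\end{equation}
the last bound coming from $G_+<0$. Since $\frac12v'-m_->0$, \eqref{Gprime} yields $G_+'\geq-\delta T^C$. Hence $G_+<0$ and \eqref{apriori} hold on the whole of $[x_1,T]$.

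\emph{Step 2: the two ends.} Let $p=T$. By \eqref{slowK}, on the slow curve issued from \eqref{start}, the function $x\mapsto v(Tx)/T$ is $C^1$ close on $[-1,1]$ to the solution of $\mathsf v\mathsf v'=3\mathsf v+2x$ with $\mathsf v(1)=m_++1$. That solution stays strictly above the two invariant lines $m_\pm x$, and its slope lies in $(m_-,m_+)$. So Lemma \ref{lem:shadow} applies. It follows that \eqref{tame} holds strictly. It also follows, for every $\omega$, that $\mathfrak m(T,\omega)$ is negligible.

Let $p=T^{-2/5}$, and suppose that it is tame. On $[1,T]$ we have $v\geq m_+x$, so $G_+<0$ implies
$$|w_+'|\leq\frac{2|m_-|w_+}v\leq\frac{w_+}{3x}\qquad\hbox{and}\qquad(w_+'')^2\leq2|m_-|w_+|w_+'|.$$
Hence $w_+$, $w_+'$ and $w_+''$ are $O(T^{-1/15})$ at $x=1$. Then $v$ is close to $m_+x$ on $[-1,1]$, and $w_-(-1)<-4$. This is a contradiction.

Let $p_*$ be the smallest number such that all of $[p_*,T]$ is tame. For $p=p_*$, one of the inequalities \eqref{tame} is an equality at some point $x_1$.

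\emph{Step 3: the lower bound.} Let $p=p_*$, and suppose that $|\mathfrak m|\leq T^{-10}$. Then \eqref{slowin} holds at $x=-T$. By \eqref{Gprime} and \eqref{apriori}, we have $G_-'\leq-(w_-')^2+\delta T^C$. Since $G_-\geq0$ at every zero $x_2$ of $w_-'$, we get at such a point
\begin{equation}\label{int}
\int_{-T}^{x_2}(w_-')^2\,dx+c\,\frac{w_-(-T)^2}T=O(T^{-2}).
\end{equation}

If $v'(x_1)=-1$, then $w_-'(x_1)<-2/5$. As $w_-'(T)>0$, there is a zero $x_2>x_1$ of $w_-'$. The bound on $v''$ shows that the integral in \eqref{int} is at least $cT^{-1/2}$, which is impossible.

If $w_-(x_1)=-1$ with $x_1>-T$, then $x_1$ is an interior minimum and we may take $x_2=x_1$. But \eqref{int} then gives $w_-(x_1)=O(T^{-1/2})$, which is impossible.

Finally, if $w_-(-T)=-1$, then $w_-'(-T)\geq0$ by \eqref{tame}, and this contradicts \eqref{slowin}. Hence $|\mathfrak m(p_*,\omega_0)|>T^{-10}$.

\emph{Step 4: dependence on the parameters.} Under \eqref{apriori}, condition \eqref{H} holds and $V_*\geq c\delta(1+|x|)$. For variations with fixed $\omega$, the quantity $\delta^{-2}\sqrt\cN$ is comparable, up to a power of $T$, to the norm of the variation of $(v,v',v'')$. By Lemma \ref{lem:lin}, the propagator of the linearization of \eqref{inner} is therefore bounded by $T^C$ on $[-T,T]$.

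Changing $\omega$ in $[\omega_0,2\omega_0]$ changes the equation and the data by $O(\delta T^C)$, hence the solution by $O(\delta T^C)$. This gives \eqref{range} and (3) for all $\omega$. Differentiating \eqref{inner} with respect to the parameters gives (1) by induction on $j$. Lastly, the state and the first integral of the exterior solution at $x=T$ differ negligibly from those used here, and the same bound propagates this difference.
\end{proof}

\subsection{From the sonic point to the center}

Let $\xi_1=\omega e^{-2\delta T}$ be the point where $x=-T$, and let $\xi_c=\omega_0/L^2$. In this subsection, primes denote $\partial_\xi$, and $\omega$ is the exact first integral of the exterior solution. We denote with a bar the solution of \eqref{ODE} that passes through the companion state at $\xi_1$.

The leading part of the slow dynamics is
\begin{equation}\label{reduced}
\frac d{ds}\log h=-3+\frac{e^{-2s}-1}{1-h}\cdotp
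\end{equation}
Its orbits in the $(V,s)$ plane are those of the field $((1-V)(3V+1-e^{-2s}),V)$, which has a saddle at the origin with slopes $m_\pm$. Let $V_0=1-h_0$ be the separatrix with $V_0\sim m_-s$ as $s\to0^-$. It is defined for all $s<0$, with $0<V_0<1$. Since the right-hand side of \eqref{reduced} is at least $e^{-2s}-4$, we have $h_0\leq Ce^{-\Omega/3}$.

\begin{lem}\label{lem:bar}
On $[\xi_c,\xi_1]$ we have $\bar V\approx\min(|s|,1)$, $\bar K\geq-1$, $\bar h(1+|\bar K|)\leq C$ and $|\log(\bar h/h_0)|\leq C\delta T$. Furthermore $\bar z(\xi_c)=-i\omega/\xi_c+O(\omega^{-9/10})$.
\end{lem}

\begin{proof}
Follow the slow curve backward from the companion state. It solves \eqref{reduced} up to an error $O(\eta)$. Initially $V\geq\frac25|s|$. For small $|s|$ this inequality persists, because $-\dot V>1$ where equality holds.

For $s<0$, the right-hand side of \eqref{reduced} increases with $h$. So $|\log(h/h_0)|$ can grow backward only by the integral of the error, which is $O(\delta T^{-2})$. Its initial value is at most $C\delta T$. This gives all the bounds on the slow curve, by \eqref{slowK} and the definition of $\Omega$. Lemma \ref{lem:shadow} transfers them to the exact solution.
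\end{proof}

Let $q=\ell-\bar\ell$ and $\zeta=q-(\chi-\bar\chi)$, so that $\zeta(\xi_1)=0$. With $n(q)=e^q-1-q$, we infer from \eqref{form2} that
\begin{equation}\label{qeq}
q''+\frac3{2\xi}q'+\bar Vq-\bar h\,n(q)=\zeta,\qquad\xi\zeta'=\frac32(q-\zeta).
\end{equation}
The function $Z=q'-i\sqrt{\bar V}q$ extends \eqref{Zdef} to all $\xi$.

\begin{prop}\label{prop:inner}
Let $\xi_2\in[\xi_c,\xi_1]$. Assume that $Z(\xi_1)\neq0$ and that
\begin{equation}\label{thresh}
|Z|\leq\omega^{-9/20}\,\bar V\quad\hbox{on }[\xi_2,\xi_1].
\end{equation}
Then $\zeta=o(|Z|)$ and, for $\xi_2\leq\xi\leq\tilde\xi\leq\xi_1$,
\begin{equation}\label{growth}
\frac{|Z|}{\bar V}(\tilde\xi)\leq C\frac{|Z|}{\bar V}(\xi),\qquad|Z(\xi)|\leq\omega_0^{C_*}|Z(\xi_1)|,
\end{equation}
where $C_*$ is an absolute constant. If $\xi_2=\xi_c$, the continuous argument of $Z$ satisfies
\begin{equation}\label{phase}
\arg Z(\xi_c)-\arg Z(\xi_1)=\theta_0\omega-\xi_c+O(\omega^{7/10}),\quad\theta_0\triangleq\int_{-\infty}^02\sqrt{V_0}\,e^{2s}ds>0 .
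\end{equation}
\end{prop}

\begin{proof}
We assume $|\zeta|\leq10^{-3}\sqrt{\bar V}|Z|$, which holds near $\xi_1$, and we shall improve this bound. Two quantities are small: $1/(\xi\bar V^{3/2})\leq CT^{-3/2}$ and, by \eqref{thresh}, $|q|/\bar V\leq|Z|/\bar V^{3/2}\leq\omega^{-1/10}$. Set
$$H=\xi^{3/2}\Bigl(\frac12q'^2+\frac12q^2-\bar h\,n(q)-q\zeta\Bigr).$$
From \eqref{qeq} and $2\xi\bar h'=(\bar K-2)\bar h$ we get the exact identity
$$H'=-\sqrt\xi\,\Bigl(\frac34(q'^2+q^2)+\frac12(\bar K+1)\bar h\,n(q)\Bigr).$$
Let $\tilde H=H-\frac38\sqrt\xi\,qq'/\bar V$. Up to a relative error of one percent, $\tilde H=\frac12\xi^{3/2}|Z|^2$. Up to one percent of $\sqrt\xi|Z|^2/\bar V$, the derivative of $\sqrt\xi\,qq'/\bar V$ is $\sqrt\xi(q'^2-\bar Vq^2)/\bar V$. As $\bar K\geq-1$ and $n\geq0$, we obtain
$$\frac{1.4}{\bar V}\,\tilde H\leq-\frac{d\tilde H}{ds}\leq\frac C{\bar V}\,\tilde H .$$
By Lemma \ref{lem:bar}, $\int ds/\bar V\leq CL$, and $\bar V\leq0.7|s|$ for $C\delta T\leq|s|\leq c$. Both inequalities in \eqref{growth} follow.

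Next, $\tilde\zeta\triangleq\zeta+3q'/(2\xi\bar V)$ satisfies
$$\Bigl|\xi\tilde\zeta'-\frac{3\bar h}{2\bar V}\tilde\zeta\Bigr|\leq C\Bigl(\frac{|Z|^2}{\bar V^2}+\frac{|Z|}{\xi\bar V^2}\Bigr).$$
The coefficient of $\tilde\zeta$ has the good sign for a backward integration. Using the first inequality in \eqref{growth}, we find
$$|\zeta|\leq CL\Bigl(\frac{|Z|^2}{\bar V}+\frac{|Z|}{\xi\bar V}\Bigr)=o\bigl(\sqrt{\bar V}|Z|\bigr).$$
This closes the bootstrap.

Finally, \eqref{qeq} now gives $|Z'/Z+i\sqrt{\bar V}|\leq CL(\omega^{-9/20}+1/(\xi\bar V))$. Integrate this, and use $|\bar V-V_0|\leq C\delta T$ and the fact that $h_0$ is negligible for $\xi\leq\xi_c$. This yields \eqref{phase}.
\end{proof}

It remains to describe the regular solutions at $\xi_c$. For every $a$, we use $(\ell,\omega,z)$, defined by the formulas of the case $a=0$, as coordinates on the states at that point.

\begin{lem}\label{lem:center}
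Let $a=0$, $\omega\in[\omega_0/2,3\omega_0]$ and $\ell_c\leq-L^2/4$. There is a regular solution with first integral $\omega$ and $\ell(\xi_c)=\ell_c$, for which $z(\xi_c)$ is a smooth function
$$z^{\rm reg}_0(\ell_c,\omega)=-\frac{i\omega}{\xi_c}+\Gamma(\tfrac32)\,\omega\,\xi_c^{-3/2}e^{i(\frac{3\pi}4-\xi_c)}+O(\omega^{-9/10}).$$
On any compact set of such $(\ell_c,\omega)$ and for small $a$, there is a continuous function $z^{\rm reg}_a$ whose graph consists of states of regular solutions, and $z_a^{\rm reg}\to z_0^{\rm reg}$ uniformly as $a\to0$.
\end{lem}

\begin{proof}
Drop the term $e^\ell$ in \eqref{form2}. The regular solution is then
$$z=(\omega-i)\,\xi^{-3/2}e^{-i\xi}\int_0^\xi\sqrt\sigma\,e^{i\sigma}d\sigma,\qquad\ell(\xi)=\ell_c+\omega\bigl(f(\xi)-f(\xi_c)\bigr)+O(L),$$
where $f$ is the function of Lemma \ref{lem:gibbs}. By that lemma, $\omega(f(\xi)-f(\xi_c))\leq1$ on $[0,\xi_c]$. So $e^\ell\leq e^{-L^2/5}$ on that interval.

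Restoring $e^\ell$ is therefore a perturbation that is negligible in $C^1$, and the contraction principle applies. The expansion of $z_0^{\rm reg}$ follows from
$$\int_0^\xi\sqrt\sigma\,e^{i\sigma}d\sigma=-i\sqrt\xi\,e^{i\xi}+\Gamma(\tfrac32)e^{3\pi i/4}+O(\xi^{-1/2}).$$
The map $(\ell(0),\omega)\mapsto(\ell_c,\omega)$ is a diffeomorphism onto its image, so the last claim follows from the implicit function theorem.
\end{proof}

\subsection{The proof of Theorem \ref{thm:profile}}\label{ss:end}

Fix an integer $j\geq30(C_*+2)$. Choose $\theta$ so small that $T^{C_j}$ and all the powers of $T$ met above are at most $\omega_0^{1/100}$. Then choose $N$ so large that negligible quantities are $O(\omega_0^{-C_*-10})$.

\subsubsection*{Step 1: The amplitude}
Let $\cO$ be the relatively open set of $(p,\omega)\in[p_*,T]\times[\omega_0,2\omega_0]$ for which the exterior solution with $a=0$ extends to $\xi_c$ and satisfies \eqref{thresh} strictly on $[\xi_c,\xi_1]$. On $\overline\cO$ the solution extends to $\xi_c$ as well, and $\ell(\xi_c)\leq-L^2/4-1$ by Lemma \ref{lem:bar}. So we may define on $\overline\cO$ the continuous function
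$$\cA=\frac{z-\bar z}{z_0^{\rm reg}(\ell,\omega)-\bar z}\quad\hbox{at }\xi=\xi_c .$$
By Proposition \ref{prop:inner}, the numerator is $Z(\xi_c)(1+o(1))$. By Lemmas \ref{lem:bar} and \ref{lem:center}, the denominator has modulus $\approx L^3\omega_0^{-1/2}$ and argument $\frac{3\pi}4-\xi_c+o(1)$. We deduce three facts.
\begin{itemize}
\item The side $p=T$ lies in $\cO$, and $|\cA|<1/2$ on it. This follows from Proposition \ref{prop:sonic}(2) and \eqref{growth}.
\item The side $p=p_*$ does not meet $\overline\cO$. Indeed $|Z(\xi_1)|\geq c\,\omega_0^{-1}T^{-10}$ there, which exceeds $\omega^{-9/20}\bar V(\xi_1)\leq C\omega_0^{-67/60}T$.
\item On $\overline\cO\setminus\cO$, equality holds somewhere in \eqref{thresh}. By \eqref{growth}, $|Z(\xi_c)|\geq c\,\omega_0^{-9/20}$, so $|\cA|>2$.
\end{itemize}
In particular, the set $\cS=\{1/2\leq|\cA|\leq2\}$ is a compact subset of $\cO$. By \eqref{growth}, we have $|\mathfrak m|\geq\omega_0^{-C_*}$ on $\cS$.

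\subsubsection*{Step 2: The phase}
Rescale the parameter rectangle to the unit square, and apply Lemma \ref{lem:poly} to $\mathfrak m$ with $\rho=\omega_0^{-C_*}$. The integer $n$ in that lemma is $O(\omega_0^{1/30})$. We obtain an interval $I_0\subset[\omega_0,2\omega_0]$ of length at least $\omega_0^{9/10}$ with the following property. On the part $\cS_0$ of $\cS$ where $\omega\in I_0$, the function $\mathfrak m$, hence also $Z(\xi_1)$, has a continuous argument whose oscillation is $O(\omega_0^{1/30})$.

Let $\omega_1$ be the midpoint of $I_0$. By \eqref{phase}, and after subtracting a suitable multiple of $2\pi$, the function $\cA$ has a continuous argument on $\cS_0$ of the form
\begin{equation}\label{Theta}
\Theta=\theta_0(\omega-\omega_1)+O(\omega_0^{7/10}).
\end{equation}

\subsubsection*{Step 3: Matching}
We now fix $\omega_0$ and let $a>0$ be small. By continuity, the exterior solutions with parameters in $\cS_0$ extend to $\xi_c$. Define $\cA_a$ like $\cA$, using their states and $z_a^{\rm reg}$, and keeping $\bar z$ unchanged. Then $\cA_a\to\cA$ uniformly on $\cS_0$. If $\cA_a=1$, the exterior solution is regular.

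We define three continuous functions on $[p_*,T]\times I_0$.
\begin{itemize}
\item $f_1$ is $\log|\cA|$ truncated to $[-\log2,\log2]$ on $\cO$, and equals $\log2$ outside $\cO$.
\item $f_2$ is a Tietze extension of $\Theta$ that still satisfies \eqref{Theta}.
\item $f_3$ is a Tietze extension of $\log(\cA_a/\cA)$ with $|f_3|\leq1/2$.
\end{itemize}
The real part of $f_1+if_2+f_3$ has opposite signs on the sides $p=p_*$ and $p=T$. Its imaginary part has opposite signs on the other two sides. By the Poincar\'e-Miranda theorem, this function has a zero. At that point $|f_1|\leq1/2<\log2$, so the point lies in $\cS_0$, and $\cA_a=1$.

We have thus found, for every small $a>0$, a solution of \eqref{ODE} on $(0,\infty)$ that is both regular and exterior. Set $R=e^{a\ell}$ and $\Phi=-\int_r^\infty U$. Since $r^2\eps=\sqrt R/b$, the decay estimates follow from Lemma \ref{lem:decay}. The parameters stay in a compact set as $a\to0$, so the uniform part of that lemma gives \eqref{unif}. \qed

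\section{Blow-up for the viscous system}\label{sec:blowup}

\subsection{Renormalization of System \eqref{NSK}}

For a spherically symmetric solution, write $u=\nabla\varphi$ and set, as in \cite{BDD},
$$c=\sqrt\varrho,\qquad\psi=\varphi+2ic .$$
Real functions of time added to $\psi$ are disregarded. We use the variables $s=-\log(T^*-t)$ and $y=e^{bs}x$, and we multiply $\psi$ by $e^{-as/2}$ without changing its name. With $W(c)=c^{2\gamma-2}/(\gamma-1)$ and $\nu_s=\nu e^{-3as/2}$, System \eqref{NSK} becomes
\begin{equation}\label{psi}
\partial_s\psi+by\cdot\nabla\psi+\frac a2\psi+\frac12\nabla\psi\cdot\nabla\psi+ic\Delta\psi+W(c)=\nu_s\cV,\qquad\nabla\cV=c^{-2}\nabla\Delta\varphi .
\end{equation}
The product $\nabla\psi\cdot\nabla\psi$ is bilinear, and $\cV$ exists by radial symmetry. The function $\bar\psi=\Phi+2i\sqrt R$ is a stationary solution for $\nu=0$.

Let $r_0\in(0,1]$. Let $\vartheta(x)$ be a radial cut-off, equal to $1$ for $|x|\leq r_0$ and to $0$ for $|x|\geq2r_0$. We perturb
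$$\psi_*=\vartheta\bar\psi+2i(1-\vartheta)e^{-as/2},\qquad c_*=\tfrac12\Im\psi_* .$$
In the original variables, $\psi_*$ solves the inviscid equation up to an error supported in $r_0\leq|x|\leq2r_0$. By Theorem \ref{thm:profile}, that error is bounded together with all its space derivatives.

By \eqref{unif}, there is $C_1$, independent of $a$ and $r_0$, such that for large $s$
\begin{equation}\label{back}
|W'(c_*)|\leq C_1,\qquad|\nabla^2\psi_*|\leq C_1a\jy^{-1},\qquad\tfrac12\jy^{-a/b}\leq c_*\leq2 .
\end{equation}
We fix an integer $M\geq C_1+3$, and then take $a$ small in terms of $M$. This determines $\gamma_0$. From now on, constants may depend on $M,a,r_0,\nu$, except that $C_M$ depends only on $M$ and $C_1$.

We have $c_*\gtrsim\sqrt R+e^{-as/2}$ and $|\nabla^j\psi_*|\lesssim\jy^{-j}$ for $j\geq1$. If $c/c_*\in[1/2,2]$ and $k\leq2M+2$, then
\begin{equation}\label{Wk}
|W^{(k)}(c)|\lesssim\jy^{-19/10}\ \hbox{ for }|x|\leq2r_0,\qquad|W^{(k)}(c)|\lesssim e^{-9s/10}\ \hbox{ for }|x|\geq2r_0 .
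\end{equation}

\subsection{The energy estimate}

Let $\phi=\psi-\psi_*$, and define
$$E_m=\int c^{2m+1}|\Delta^m\phi|^2dy,\qquad E=E_1+E_M+|\Im\phi(0)|^2 .$$
If $c/c_*\in[1/2,2]$, then \eqref{back}, the weighted estimate \eqref{CZ} and interpolation give
\begin{equation}\label{weak}
\sum_{j=2}^{2M}\|\jy^{-1/20}\nabla^j\phi\|_{L^2}\leq C_M\sqrt E .
\end{equation}
Since $\phi$ is radial, we have $r^2\phi'=\int_0^r\sigma^2\Delta\phi\,d\sigma$. Together with the radial Sobolev inequality, this yields
\begin{equation}\label{point}
\jy^{-11/20}|\Im\phi|+\jy^{9/20}|\nabla\phi|+\jy^{9/10}\sum_{j=2}^{2M-2}|\nabla^j\phi|\lesssim\sqrt E .
\end{equation}
The spare decay in these bounds absorbs all the powers of $c$ that occur below.

\begin{lem}\label{lem:energy}
There is a ball $B$ such that, with $[\phi]\triangleq|\Im\phi(0)|+\|\nabla\phi\|_{L^2(B)}$, the following holds for large $s$. As long as $E\leq1$ and $c/c_*\in[1/2,2]$,
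\begin{equation}\label{energy}
\frac{dE}{ds}\leq-\frac14E+C[\phi]^2+CE^{3/2}+Ce^{-3as/2}\sqrt E
\end{equation}
and
\begin{equation}\label{ratio}
\frac d{ds}\|\log(c/c_*)\|_{L^\infty}\leq C(\sqrt E+e^{-s}).
\end{equation}
\end{lem}

\begin{proof}
Let $u=\nabla\varphi$ and $D=\partial_s+(by+u)\cdot\nabla$. The imaginary part of \eqref{psi} reads
\begin{equation}\label{Dc}
Dc=-\tfrac12(a+\div u)\,c .
\end{equation}
Hence $D\log(c/c_*)=-\frac12\Delta\Re\phi-\nabla\Re\phi\cdot\nabla\log c_*+O(e^{-s})$, and \eqref{ratio} follows from \eqref{point}.

Let $m\in\{1,M\}$ and $\Psi=\Delta^m\phi$. Subtract the equation of $\psi_*$ from \eqref{psi} and apply $\Delta^m$. The terms containing $2m+1$ or $2m+2$ derivatives of $\phi$ combine to give
\begin{equation}\label{Psi}
D\Psi+\Bigl(2mb+\frac a2\Bigr)\Psi+ic^{-2m-1}\div(c^{2m+2}\nabla\Psi)=\mathcal R+\nu_s\Delta^m\cV .
\end{equation}
Here $\mathcal R$ is made of $\Delta^m(W(c_*)-W(c))$, of the cut-off error, and of terms
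$$\nabla^j\psi_*\,\nabla^{2m+2-j}\phi\quad(2\leq j\leq2m+2),\qquad\nabla^j\phi\,\nabla^{2m+2-j}\phi\quad(2\leq j\leq2m),$$
in which real and imaginary parts may be taken. Only $\Im\phi$ occurs undifferentiated.

The last term on the left of \eqref{Psi} is skew-symmetric for the weight $c^{2m+1}$. Using \eqref{Dc}, we get
\begin{multline*}
\frac{dE_m}{ds}=\int c^{2m+1}|\Psi|^2\Bigl((3-4m)b-(m+\tfrac32)a-(m-\tfrac12)\div u\Bigr)dy\\
+2\Re\int c^{2m+1}\overline\Psi\,(\mathcal R+\nu_s\Delta^m\cV)\,dy .
\end{multline*}
By \eqref{back} and \eqref{point}, the first integral is at most $((3-4m)b+C_Ma+C\sqrt E)E_m$. We now bound the other terms.

\emph{Linear terms of order $2M$.} These are $\frac12W'(c_*)\Im\Psi$ and $\nabla^2\psi_*\nabla^{2M}\phi$, for $m=M$. By \eqref{back} and \eqref{weak}, they contribute at most $C_1E_M+C_MaE$.

\emph{Other linear terms.} In the region $|x|\leq2r_0$, they are bounded by sums of
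$$\jy^{-19/10-(2-j)_+}|\nabla^j\phi|,\qquad j<2M,$$
with $\Im\phi$ in place of $\phi$ when $j=0$. By \eqref{weak}, \eqref{point} and Rellich's theorem, their $L^2$ norm is at most $\epsilon\sqrt E+C_\epsilon[\phi]$ for any given $\epsilon>0$, provided $B$ is large enough.

\emph{Nonlinear terms.} In $\nabla^j\phi\,\nabla^{2m+2-j}\phi$, one factor has order at most $2M-2$. We bound it by \eqref{point} and the other one by \eqref{weak}. In the region $|x|\leq2r_0$, the part of $\Delta^m(W(c)-W(c_*))$ that is at least quadratic in $\phi$ is treated in the same way, using \eqref{Wk}. All these terms are $O(E)$ in $L^2$.

\emph{The outer region.} For $|x|\geq2r_0$, $\psi_*$ is constant in space. We have $|\Im\phi|\lesssim1$, and $\|\nabla^{2m}\phi\|_{L^2}\lesssim e^{s/20}$ because $c\gtrsim e^{-as/2}$. By \eqref{Wk} and the Gagliardo-Nirenberg inequalities, the pressure term is $O(e^{-s/2})$ in $L^2$ there. The cut-off error is also $O(e^{-s/2})$ in $L^2$.

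\emph{Viscous terms.} We have
$$\Delta^m\cV=\Delta^{m-1}\div(c^{-2}\nabla\Delta\varphi)=c^{-2}\Delta\Re\Psi+(2m-1)\nabla c^{-2}\cdot\nabla\Re\Psi+\mathcal R'.$$
The remainder $\mathcal R'$ consists of terms $\nabla^jc^{-2}\,\nabla^{2m+2-j}\Re\psi_*$ with $j\leq2m-1$, and of terms $\nabla^jc^{-2}\,\nabla^{2m+2-j}\Re\phi$ with $2\leq j\leq2m-1$. By \eqref{weak} and \eqref{point}, it is bounded in $L^2$. After integrating by parts, the first two terms contribute
$$-2\nu_s\int c^{2m-1}|\nabla\Re\Psi|^2+C\nu_s\int\Delta(c^{2m-1})(\Re\Psi)^2\leq C\nu_sE .$$

Finally, the time derivative of $\Im\phi(0)$ is bounded by $C(\epsilon\sqrt E+C_\epsilon[\phi]+E)$. Since $b$ is close to $1/2$ and $(4M-3)b\geq C_1+1$, adding all these bounds gives \eqref{energy}.
\end{proof}

By Proposition \ref{prop:local} and the decay of the physical energy, the solution can be continued as long as the assumptions of Lemma \ref{lem:energy} hold.

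\subsection{The linearized system}

Let $X$ be the real Hilbert space of radial complex functions, modulo real constants, with norm
$$\|\phi\|_X^2=\sum_{m\in\{1,M\}}\int R^{m+\frac12}|\Delta^m\phi|^2dy+|\Im\phi(0)|^2 .$$
By Hardy's inequality, $C_c^\infty$ is dense in $X$. The bounds \eqref{weak} and \eqref{point} hold with $\|\phi\|_X$ in place of $\sqrt E$, and $\|\phi\|_X^2\lesssim E$. The linearization of \eqref{psi} at $\bar\psi$, for $\nu=0$, is
\begin{equation}\label{linear}
\partial_s\phi+by\cdot\nabla\phi+\frac a2\phi+\nabla\bar\psi\cdot\nabla\phi+i\sqrt R\,\Delta\phi+\frac12\bigl(i\Delta\bar\psi+W'(\sqrt R)\bigr)\Im\phi=0 .
\end{equation}

\begin{lem}\label{lem:semigroup}
Equation \eqref{linear} defines a semigroup $S(\sigma)$ of bounded operators on $X$. There are $\beta\in(0,\min(a,1/16))$, a projection $\Pi$ of finite rank that commutes with $S(1)$, and a norm $|\cdot|$ on its range, such that for all integers $n\geq0$
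$$\|S(n)(1-\Pi)\|\lesssim e^{-2\beta n},\qquad|S(1)\Pi\phi|\geq e^{-\beta/2}|\Pi\phi| .$$
Moreover, given $\sigma_0,\alpha>0$, there is $\epsilon_0>0$ with the following property. Let a solution of \eqref{psi} satisfy at some time $s_1$
\begin{equation}\label{smalldata}
\sqrt E\leq\epsilon\leq\epsilon_0,\qquad e^{-3as_1/2}\leq\epsilon_0\,\epsilon,\qquad\|\log(c/c_*)\|_{L^\infty}\leq1/2 .
\end{equation}
Then it exists on $[s_1,s_1+\sigma_0]$, and for $\sigma\leq\sigma_0$ the difference $d=\phi(s_1+\sigma)-S(\sigma)\phi(s_1)$ satisfies
\begin{equation}\label{approx}
[d]+|\Pi d|\leq\alpha\epsilon .
\end{equation}
\end{lem}

\begin{proof}
\emph{Uniqueness.} Solutions of \eqref{linear} in $L^\infty_{loc}(\R_+;X)$ are unique. Indeed, we may repeat the estimate of $E_1$ with weight $R^{3/2}$ and a cut-off at $|y|=\Lambda$. The errors due to the cut-off vanish as $\Lambda\to\infty$, by \eqref{weak}. The lower order terms are controlled by $\|R^{3/4}\Delta\phi\|_{L^2}$ and by a smooth local average of $\Im\phi$. The derivative of that average is controlled by the same two quantities, and Gronwall's lemma applies.

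\emph{Compactness.} Consider solutions $\phi_k$ satisfying \eqref{smalldata} with parameters $s_k$, $\epsilon_k$ and $\epsilon_0\to0$. By Lemma \ref{lem:energy}, they exist on $[s_k,s_k+\sigma_0]$ and satisfy $E\lesssim\epsilon_k^2$ there. So $\phi_k(s_k+\cdot)/\epsilon_k$ is bounded in $X$, and by the equation its time derivative is bounded in $H^2_{loc}$. Along a subsequence, it converges weakly in $X$, uniformly in time. The quadratic terms and the viscous term vanish locally in the limit, and $\psi_*=\bar\psi$ on any given ball for large $s$. Hence the limit solves \eqref{linear}.

\emph{Existence.} Apply this to the data $\epsilon_k\phi_0$, with $\phi_0\in C_c^\infty$ small and $\epsilon_k=e^{-as_k}$. We get a solution $S(\sigma)\phi_0$ of \eqref{linear}. By \eqref{energy} and lower semicontinuity,
$$\|S(\sigma)\phi_0\|_X^2\leq e^{-\sigma/4}\|\phi_0\|_X^2+C\int_0^\sigma[S(\sigma')\phi_0]^2\,d\sigma' .$$
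By uniqueness, Gronwall's lemma and density, $S$ extends to a semigroup on $X$ that satisfies this inequality.

\emph{Spectral decomposition.} By Rellich's and Ascoli's theorems, the last integral is the square of a compact seminorm of $\phi_0$. So Proposition \ref{prop:ess} shows that the essential spectral radius of $S(1)$ is at most $e^{-1/8}$. Let $\Pi$ be the spectral projection on the eigenvalues of modulus at least $1$. The two bounds follow for a small $\beta$ and a suitable norm.

\emph{Approximation.} If \eqref{approx} failed along a sequence, then $\phi_k(s_k+\sigma)/\epsilon_k$ and $S(\sigma)\phi_k(s_k)/\epsilon_k$ would converge weakly to the same solution of \eqref{linear}, by compactness and uniqueness. As $[\cdot]$ and $\Pi$ are compact, this is a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

By density, there is a linear map $\mathcal J$ from the range of $\Pi$ to the radial functions of $C_c^\infty$, such that $\Pi\mathcal J$ is the identity. We choose a large integer $n_0$, then a small $\alpha$, then a small $\epsilon$, and then $s_0$ with $e^{-3as_0/2}\leq\epsilon^2$. We set $T^*=e^{-s_0}$ and consider the data
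$$\phi(s_0)=\mathcal Jp,\qquad|p|\leq\alpha\epsilon .$$
Write $\phi_n=\phi(s_0+n)$ and $\epsilon_n=\epsilon e^{-\beta n}$. Below, $o(1)$ denotes a quantity that tends to $0$ with $\epsilon$, uniformly in $n$.

\subsubsection*{Step 1: Only the unstable modes need to be controlled}
We claim that if $|\Pi\phi_j|\leq\alpha\epsilon_j$ for all $j\leq n$, then the solution exists up to time $s_0+n+1$ and satisfies
\begin{equation}\label{boot}
\sqrt{E(s)}\leq\epsilon e^{-\beta(s-s_0)},\qquad\|\log(c/c_*)\|_{L^\infty}\leq1/2 .
\end{equation}

Assume \eqref{boot} up to some time $s=s_0+j+\sigma$ with $j\leq n$ and $\sigma\in[0,1]$. If $j\geq n_0$, apply \eqref{approx} from time $s_0+j-n_0$, and split $\phi_{j-n_0}$ with $\Pi$. This gives
$$[\phi(s)]\leq\bigl(Ce^{-\beta n_0}+C_{n_0}\alpha+o(1)\bigr)\epsilon_j .$$
If $j<n_0$, the same bound follows by starting from $s_0$, where $\sqrt E\lesssim\alpha\epsilon$. The factor in front of $\epsilon_j$ is as small as we wish. Since $2\beta<1/8$ and $e^{-3as/2}\leq\epsilon\,\epsilon_j$, inequality \eqref{energy} improves the first bound in \eqref{boot} by a factor $2$. Inequality \eqref{ratio} gives $\|\log(c/c_*)\|_{L^\infty}=o(1)$. The claim follows by continuity.

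\subsubsection*{Step 2: Choice of the data}
Let $\cO_n$ be the open set of $p$ such that $|\Pi\phi_j|<\alpha\epsilon_j$ for all $j\leq n$. On $\overline{\cO_n}$, the map $p\mapsto\Pi\phi_{n+1}$ is defined and continuous, and by \eqref{approx}
$$|\Pi\phi_{j+1}-S(1)\Pi\phi_j|=o(1)\,\epsilon_j\qquad\hbox{for }j\leq n .$$
Hence $|\Pi\phi_j|=\alpha\epsilon_j$ implies $|\Pi\phi_{j+1}|>\alpha\epsilon_{j+1}$. It follows that $|\Pi\phi_n|=\alpha\epsilon_n$ on $\partial\cO_n$. By excision and homotopy,
$$\deg(\Pi\phi_{n+1},\cO_{n+1},0)=\deg(\Pi\phi_{n+1},\cO_n,0)=\pm\deg(\Pi\phi_n,\cO_n,0).$$
Since $\Pi\phi_0=p$, none of these degrees vanishes. The nested compact sets $\overline{\cO_n}$ are thus nonempty, and they have a common point. For this $p$, the bounds \eqref{boot} hold for all $s\geq s_0$. If $\Pi=0$, Step 1 gives this directly.

\subsubsection*{Step 3: Conclusion}
The corresponding solution of \eqref{NSK} is smooth on $[0,T^*)$, and its data equal $(1,0)$ outside a ball. Since $c\approx c_*$, its density is bounded away from zero and has the announced size for $|x|\leq r_0$. By \eqref{point} and \eqref{boot}, $\nabla\phi\to0$ uniformly and $\Im\phi\to0$ locally uniformly. This gives the convergence to the profile. It also gives the rate for $\|u\|_{L^\infty}$, because $\Delta\Phi(0)=-a\neq0$.

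Finally, for $|x|\leq2r_0$ and small $\epsilon$, the data satisfy
$$\varrho_0\lesssim|x|^{-a/b},\qquad|u_0|+|\nabla\sqrt{\varrho_0}|\lesssim|x|^{-1-\frac a{2b}},$$
with constants independent of $r_0$. As $\gamma a/b$ is close to $2$, their energy is $O(\sqrt{r_0})$. Taking $r_0$ small at the outset completes the proof. \qed

\appendix
\section{Auxiliary results}

We first recall the local theory. See \cite{HL,DD} for the viscous case and \cite{BDD} for $\mu=\lambda=0$.

\begin{prop}\label{prop:local}
If $(\varrho_0-\bar\varrho,u_0)\in H^\infty(\R^3)$ and $\inf\varrho_0>0$, then \eqref{NSK} has a unique maximal solution with $(\varrho-\bar\varrho,u)\in C([0,T^*);H^\infty)$ and positive density. It depends continuously on the data. If $T^*$ is finite, then $\|\varrho^{-1}\|_{L^\infty}+\|(\varrho-\bar\varrho,u)\|_{H^5\times H^4}$ is unbounded on $[0,T^*)$.
\end{prop}

For $|\sigma|<3/2$, the weight $\jy^{2\sigma}$ is in the Muckenhoupt class $A_2$ of $\R^3$. Hence, by \cite{CF},
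\begin{equation}\label{CZ}
\|\jy^\sigma\nabla^{2m}\phi\|_{L^2}\leq C_{m,\sigma}\|\jy^\sigma\Delta^m\phi\|_{L^2}\qquad\hbox{for }\phi\in C_c^\infty(\R^3).
\end{equation}

The next statement is a consequence of Nussbaum's formula \cite{Nu}.

\begin{prop}\label{prop:ess}
Let $S$ be a bounded operator on a Banach space. Assume that $\|S^n\phi\|\leq\rho^n\|\phi\|+p_n(\phi)$ for all $n$, where each $p_n$ is a seminorm for which the unit ball is precompact. Then, for every $\rho'>\rho$, the spectrum of $S$ outside the disc of radius $\rho'$ consists of finitely many eigenvalues of finite algebraic multiplicity.
\end{prop}

We end with two lemmas used in Section \ref{sec:profile}.

\begin{lem}\label{lem:poly}
Let $\mathfrak m\in C^j([0,1]^2;\C)$ and $\rho>0$. There are an integer $n\leq C_j(1+\|\mathfrak m\|_{C^j}/\rho)^{1/j}$ and an interval $I\subset[0,1]$ of length at least $1/(2n^2+2)$ with the following property. On $([0,1]\times I)\cap\{|\mathfrak m|\geq\rho\}$, the function $\mathfrak m$ has a continuous argument whose oscillation is at most $2\pi(n+2)$.
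\end{lem}

\begin{proof}
By Jackson's theorem \cite[Chap.~5]{Ti}, there is a complex-valued polynomial $\mathsf P$ in two real variables, of degree at most $n$, with $|\mathfrak m-\mathsf P|<\rho/2$. By Sard's theorem we may add a small constant so that $0$ is a regular value of $\mathsf P$. By B\'ezout's theorem, $\mathsf P$ then has at most $n^2$ zeros. So it does not vanish on some strip $[0,1]\times I$ of the stated width, and it has a continuous argument there.

On a segment, $\Im\mathsf P$ either vanishes identically or has at most $n$ zeros. Hence the argument varies by at most $\pi(n+1)$ along any segment of the strip. Where $|\mathfrak m|\geq\rho$, the arguments of $\mathfrak m$ and $\mathsf P$ differ by less than $\pi/2$.
\end{proof}

The first assertion below expresses the classical absence of the Gibbs phenomenon for means of order $1/2$.

\begin{lem}\label{lem:gibbs}
Let $f(\xi)=\int_0^1\sqrt{1-\sigma}\,\sin(\xi\sigma)\,d\sigma/\sigma$. Then $f<\pi/2$ on $[0,\infty)$, and $f(\xi)=\frac\pi2-\frac1{2\xi}+O(\xi^{-3/2})$ at infinity. Consequently, $f(\xi)\leq f(\xi_c)+C\xi_c^{-3/2}$ whenever $\xi\leq\xi_c$ and $\xi_c$ is large.
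\end{lem}

\begin{proof}
Write $\sin(\xi\sigma)=\Im e^{i\xi\sigma}$, and move the contour to the vertical half-lines issued from $0$ and $1$. This gives
$$\Bigl|\frac\pi2-f(\xi)-\int_0^\infty\frac{e^{-\xi y}\,dy}{\bigl(2+2\sqrt{1+y^2}\bigr)^{1/2}}\Bigr|\leq\Gamma(\tfrac32)\,\xi^{-3/2}.$$
The integral lies between $\frac1{2\xi}-\frac1{8\xi^3}$ and $\frac1{2\xi}$. This proves the expansion. It also proves $f<\pi/2$ for $\xi\geq3.4$, since there $\frac12\sqrt\xi-\frac18\xi^{-3/2}>0.9>\Gamma(\frac32)$.

For $\xi\leq3.4$, the bound $\sin x\leq x-x^3/6+x^5/120$ gives
$$f(\xi)\leq\frac23\xi-\frac8{315}\xi^3+\frac{32}{51975}\xi^5 .$$
This polynomial is increasing, and its value at $3.4$ is less than $1.55$. The last assertion follows from the first two.
\end{proof}

\end{document}
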